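\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Ha}{\mathrm{Ha}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{claim}[definition]{Claim}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\title{Canonical lifts of Jacobians modulo $p^2$}
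\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dwork and Ogus proved that the canonical lift of a general Jacobian of genus $g\ge 4$ is not a Jacobian, even modulo $p^2$. We determine the dimension of the set of exceptions, for $p$ large and away from finitely many special subvarieties. It has codimension $(g-2)(g-3)/2$ if $g\le 9$ and is finite if $g\ge 10$. The threshold is sharp.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An ordinary abelian variety over $k=\overline{\Fb}_p$ has a distinguished lift to the Witt vectors $W=W(k)$, the \emph{canonical lift} of Serre and Tate. All its endomorphisms and polarisations extend to this lift. A smooth projective curve over $k$ with ordinary Jacobian is called \emph{pre-$W_2$-canonical} if it has a lift to $W_2=W/p^2$ whose principally polarised Jacobian is the canonical lift modulo $p^2$.

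\begin{theorem}[Dwork--Ogus \cite{DO}]
If $p$ is odd and $g\ge 4$, the pre-$W_2$-canonical curves are nowhere dense in the moduli space $\Mc_{g,k}$.
\end{theorem}

This leaves open how many such curves there are. Away from the hyperelliptic locus they are cut out by $\binom{g-2}{2}$ equations, one for each normal direction to $\Mc_g$ in $\Ac_g$. The codimension of every component thus lies between $1$ and $\binom{g-2}{2}$. To our knowledge, no better general bound has been published.

Much more is known over $W$ itself. Oort and Sekiguchi \cite{OS} also found Jacobians whose canonical lift is not a Jacobian. Canonical lifts have complex multiplication, which ties the subject to Coleman's conjecture \cite{Col}, and Moonen \cite{Moo10} used the obstruction of \cite{DO} to classify the special families of cyclic covers of the line. Moonen \cite{MooII} also proved that the Zariski closure of a set of canonical lifts is a finite union of special subvarieties, and Tsimerman \cite{Tsi} extended this to all CM points. These theorems do not control a congruence modulo $p^2$, which need not come from a CM Jacobian.

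Our main result is the following. Let $\Sigma_g\subset \Mc_g(k)$ be the set of non-hyperelliptic pre-$W_2$-canonical curves. Its expected dimension is $e_g=3g-3-\binom{g-2}{2}$, which is negative for $g\ge 10$. For smaller $g$ we record it together with an auxiliary integer $m_g$.
\[
\begin{array}{c|cccccc}
g&4&5&6&7&8&9\\ \hline
e_g&8&9&9&8&6&3\\
m_g&15&11&13&43&17&19
\end{array}
\]

\begin{theorem}[Main theorem]\label{thm:main}
Let $g\ge 4$. There are a finite union $E$ of proper special subvarieties of $\Ac_g$ and constants $p_0$ and $C$ with the following property. For a prime $p>p_0$, let $\Sigma_g^\circ$ be the set of curves in $\Sigma_g$ whose Jacobian does not lie on the reduction of $E$.
\begin{enumerate}
\item[(a)] If $g\le 9$, every irreducible component of $\Sigma_g^\circ$ has dimension $e_g$.
\item[(b)] If $g\ge 10$, then $\Sigma_g^\circ$ is finite, with at most $Cp^{3g-3}$ elements.
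\item[(c)] If $g\le 9$ and $p\equiv 1 \bmod m_g$, then $\Sigma_g^\circ$ is not empty.
\end{enumerate}
\end{theorem}

Part (c) holds for every choice of $E$, with $p_0$ depending on $E$. The range of $g$ in (b) therefore cannot be improved by removing more special subvarieties. We do not make $p_0$ explicit. We also prove nothing about small primes, about the components inside $E$, or about non-emptiness for the other residue classes of $p$.

Parts (a) and (b) are not particular to curves. Let $\Ac$ be the moduli scheme of principally polarised abelian varieties of dimension $g\ge 2$ with symplectic level $3$ structure. For a smooth subvariety $S\subset\Ac_{\Qbar}$ and $p$ large, we write $\Sigma(S)$ for the set of ordinary points of $S(k)$ whose canonical lift modulo $p^2$ belongs to $S(W_2)$.

\begin{theorem}\label{thm:general}
Let $S\subset \Ac_{\Qbar}$ be a smooth irreducible locally closed subvariety of dimension $n$ and codimension $c$, which lies in no proper special subvariety. There are a finite union $E$ of proper special subvarieties and a constant $C$ such that, for $p$ large, every irreducible component of $\Sigma(S)\setminus E_k$ has dimension $\max(n-c,0)$, and $\Sigma(S)$ has at most $Cp^n$ isolated points.
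\end{theorem}

The proof uses the canonical lift of Frobenius on the ordinary locus. In Serre--Tate coordinates it is the $p$-th power map, and modulo $p^2$ its effect on an equation of $S$ is, up to order $p$, linear in the logarithms of the coordinates. These logarithms are the periods. So $\Sigma(S)$ has contact of high order with the intersection of $S$ and a linear subspace of the period domain. The subspace depends on $p$, but its degree does not, and the Ax--Schanuel theorem of Mok--Pila--Tsimerman \cite{MPT} then applies uniformly.

Some of these ideas are due to others. The first-order part of our local computation is the derivative of the obstruction in \cite{DO}. Studying special points through their reduction modulo $p^2$ goes back to Raynaud \cite{Ray}, and counting them with a $p$-derivation and B\'ezout's theorem goes back to Buium \cite{Bui}. Jets were used by Urbanik \cite{Urb} to carry Ax--Schanuel to large characteristic, in his study of loci of algebraic cycles.

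Hyperelliptic Jacobians form a smooth locally closed subvariety of $\Ac_{\Qbar}$ of dimension $2g-1$ (see \cite{OSt}), whose components lie in no proper special subvariety (see \cite{AC}). Its codimension is $\binom{g-1}{2}$, so Theorem \ref{thm:general} also gives the following.

\begin{corollary}
Let $g\ge 7$ and let $p$ be large. Outside a finite union of proper special subvarieties, which is independent of $p$, only finitely many ordinary hyperelliptic curves have a hyperelliptic lift to $W_2$ with canonical Jacobian.
\end{corollary}

\subsubsection*{Leitfaden}
Section \ref{sec:prelim} turns the Ax--Schanuel theorem into a statement on jets of finite order, which survives reduction modulo large primes.

Section \ref{sec:DO} concerns the equations of $\Sigma(S)$. We linearise them up to order $p$ and bound their degree.

In Section \ref{sec:dim} the two are combined to give Theorem \ref{thm:general} and parts (a) and (b) of the main theorem. Part (c) is proved in Section \ref{sec:exist}, by showing that the components through certain CM curves leave every special subvariety.

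\section{Transcendental preliminaries}\label{sec:prelim}

The scheme $\Ac$ is smooth over $\Zb[\zeta_3,1/3]$. We denote by $(\Hc,\nabla)$ the first de Rham cohomology of the universal abelian scheme and by $\Ec\subset\Hc$ the Hodge subbundle, and we put $\lambda=\det\Ec$.

We fix an embedding $\Qbar\subset\Cb$ and, for each $p$, an embedding of $\Qbar$ into an algebraic closure of $W[1/p]$. Finitely many varieties and morphisms over $\Qbar$ spread out over a ring $R=\Oc_K[1/M]$, with $K$ a number field. For almost all $p$ this ring is mapped into $W$, and a variety $Y/\Qbar$ then gives rise to $Y_W$ and $Y_k$. The phrase \emph{for $p$ large} refers to a bound which depends only on the data over $\Qbar$.

\subsection{Special subvarieties}
Special subvarieties of $\Ac_\Cb$ are defined over $\Qbar$. An irreducible subvariety $T$ lies in a smallest one, denoted by $\langle T\rangle$. This is the image, under a finite morphism, of a connected Shimura variety $X=\Delta\backslash\Omega$ for the generic Mumford--Tate group $G$ of $T$.

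A weakly special subvariety of $X$ is the image of $\Omega_1\times\{z\}$. Here $\Omega_1\times\Omega_2\subset\Omega$ is the domain of a Shimura subdatum, decomposed according to a decomposition of its adjoint group over $\Qb$ (see \cite[Section 4]{MooI}). Hence, if $G^{\rm ad}$ is $\Qb$-simple, every proper weakly special subvariety of positive dimension lies in a proper special subvariety.

\begin{theorem}[{\cite[Theorem 1.1]{MPT}}]\label{thm:AS}
Let $V\subset\Omega\times X$ be an algebraic subvariety, and let $U$ be an irreducible component of its intersection with the graph of $\Omega\to X$. If $\dim U>\dim V-\dim X$, then the projection of $U$ to $X$ lies in a proper weakly special subvariety.
\end{theorem}

\subsection{The width of a jet}
Let $e,r\ge 1$ and let $\kappa$ be a field over $\Zb[\zeta_3,1/3]$ in which $r!$ is invertible. An \emph{$r$-jet of dimension $e$} centred at $y\in\Ac(\kappa)$ is a closed immersion
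\[
\gamma\colon \Spec \kappa[u_1,\dots,u_e]/(u)^{r+1}\longrightarrow \Ac_\kappa
\]
with support $y$. The Taylor formula for $\nabla$ identifies $\gamma^*\Hc$ with $\Hc_y\otimes\kappa[u]/(u)^{r+1}$. Given a Lagrangian complement $\Nc$ to $\Ec_y$ in $\Hc_y$, the submodule $\gamma^*\Ec$ is then the graph of a map
\[
\sum_{0<|I|\le r}\tau_I u^I,\qquad \tau_I\in\Hom(\Ec_y,\Nc).
\]

\begin{definition}
The jet $\gamma$ has \emph{width at most $d$} if, for some choice of $\Nc$, the $\tau_I$ span a vector space of dimension at most $d$.
\end{definition}

Over $\Cb$, the space of symmetric maps $\Ec_y\to\Nc$ is an affine chart of the Lagrangian Grassmannian, and $\sum\tau_Iu^I$ is the expansion of the period map along $\gamma$ in this chart.

\begin{proposition}\label{prop:jets}
Let $T\subset\Ac_{\Qbar}$ be an irreducible locally closed subvariety whose generic Mumford--Tate group has $\Qb$-simple adjoint group. Let $d\ge 0$ and $e\ge 1$ be integers with
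\[
e>d+\dim T-\dim\langle T\rangle .
\]
There exist an integer $r$ and a finite union $E$ of special subvarieties strictly contained in $\langle T\rangle$ such that, for $p$ large, every $r$-jet in $T_k$ of dimension $e$ and width at most $d$ is centred on $E_k$.
\end{proposition}

\begin{proof}
Consider the pairs $(\gamma,\Nc)$, where $\gamma$ is an $r$-jet of dimension $e$ in $T$ and the $\tau_I$ span a space of dimension at most $d$. They are the points of a scheme $J_r$ of finite type over $R[1/r!]$. Let $Y_r\subset T_{\Qbar}$ be the constructible set of their centres. Truncation of jets shows that $Y_{r+1}\subset Y_r$. The closures of the $Y_r$ therefore stabilise, say to $Y$.

\begin{claim}
Every irreducible component $Y'$ of $Y$ lies in a special subvariety strictly contained in $\langle T\rangle$.
\end{claim}

Let $y\in Y'(\Cb)$ be generic over $\Qbar$. Each $Y_r$ contains a dense open subset of $Y'$, so the fibre of $J_r(\Cb)$ over $y$ is non-empty for all $r$. A decreasing sequence of non-empty constructible subsets of a complex variety has non-empty intersection. Applying this first to the images of the truncation maps and then to their fibres, we find a compatible system $(\gamma_r,\Nc)_{r\geq 1}$ centred at $y$. It defines a smooth formal germ of dimension $e$ in $T$, whose periods lie in a linear subspace $\Lambda$ of dimension at most $d$.

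It follows that the analytic germ at $y$ of the set of points of $T$ with periods in $\Lambda$ has an irreducible component $U_0$ of dimension at least $e$. Since $U_0\subset\langle T\rangle$, we may choose the uniformisation $\Omega\to X\to\langle T\rangle$ so that the period map sends $U_0$ into $\Omega$. Let $T_X\subset X$ be the preimage of the closure of $T$. The algebraic set $(\Lambda\cap\Omega)\times T_X$ has dimension at most $d+\dim T$, and its intersection with the graph of $\Omega\to X$ contains a copy of $U_0$.

By Theorem \ref{thm:AS} and the assumed inequality, the image of $U_0$ in $X$ lies in a proper weakly special subvariety. This subvariety has positive dimension as $e\ge 1$, so it lies in a proper special subvariety. The image of the latter in $\Ac$ contains $y$ and is defined over $\Qbar$. It thus contains $Y'$, which proves the claim.

Let $E$ be the union of the special subvarieties provided by the claim, and choose $r$ with $Y_r\subset Y$. The image of $J_r$ in the model of $T$ is constructible and its generic fibre lies in $E$. After inverting finitely many primes, the whole image lies in the model of $E$.
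\end{proof}

\section{The Dwork--Ogus obstruction revisited}\label{sec:DO}

In this section $S\subset\Ac_{\Qbar}$ is smooth and locally closed, of pure dimension $n$ and codimension $c$. We take $p\ge 5$ so large that $S_W$ is a smooth subscheme of $\Ac_W$. The Frobenius automorphism of $W$ is denoted by $\sigma$.

\subsection{Serre--Tate coordinates}\label{sub:ST}
Dividing an ordinary abelian scheme by the connected part of its $p$-torsion defines a $\sigma$-semilinear lift $\phi$ of the absolute Frobenius on the $p$-adic completion of $\Ac_W^{\ord}$. We need the following facts from \cite[Theorem 2.1, Theorem 3.7.1 and Section 4]{Katz}. Let $y\in\Ac^{\ord}(k)$.
\begin{enumerate}
\item The completed local ring of $\Ac_W$ at $y$ is $W[[t_{ij}]]$, where $t_{ij}=t_{ji}$ for $1\le i,j\le g$. The canonical lift $\tilde y$ is given by $t_{ij}=0$. The coordinates $q_{ij}=1+t_{ij}$ satisfy $\phi^*q_{ij}=q_{ij}^p$.
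\item Over this ring $\Hc$ has a basis $a_1,\dots,a_g,b_1,\dots,b_g$, where the $b_i$ span $\Ec$, the $a_i$ span a Lagrangian submodule, and
\[
\nabla a_i=0,\qquad \nabla b_i=\sum_j a_j\otimes d\log q_{ij}.
\]
\item The locus over which a given endomorphism of the abelian variety $A_y$ deforms is defined by equations $\prod q_{ij}^{m_{ij}}=1$ with $m_{ij}\in\Zb_p$.
\end{enumerate}
We abbreviate an index $(i,j)$ with $i\le j$ by $\alpha$.

\subsection{Equations}
For a function $f$ on an open subset of $\Ac_W^{\ord}$ we put
\[
\delta f=\frac{\phi^*f-f^p}{p}\bmod p .
\]

\begin{lemma}\label{lemma:equations}
On an open subset where $S_W$ is defined by functions $f_i$, the set $\Sigma(S)$ is the common zero set of the $\delta f_i$ in $S^{\ord}(k)$. In particular it is closed in $S_k^{\ord}$, and its irreducible components have dimension at least $n-c$.
\end{lemma}

\begin{proof}
Let $y\in S^{\ord}(k)$. By (1) we have $(\phi^*f_i)(\tilde y)=\sigma(f_i(\tilde y))$. Since $f_i(\tilde y)\in pW$, we obtain
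\[
\sigma(f_i(\tilde y))\equiv p\,(\delta f_i)(y)\bmod p^2 .
\]
This is the first assertion. Locally $c$ functions $f_i$ suffice, which gives the second.
\end{proof}

\subsection{Linearity up to order $p$}
We use the truncated logarithm
\[
L(t)=\sum_{j=1}^{p-1}(-1)^{j-1}\,t^j/j .
\]

\begin{lemma}\label{lemma:linear}
Let $f\in W[[t_\alpha]]$ have constant term in $p^2W$ and linear term $\sum c_\alpha t_\alpha$. Then
\[
\delta f\equiv\sum_\alpha c_\alpha^p\,L(t_\alpha)\quad\text{in } k[[t_\alpha]]/(t)^p .
\]
\end{lemma}

\begin{proof}
We compute modulo the ideal $(p^2)+(t)^p$, which contains $f^p$. For $0<j<p$ one has $\binom{p}{j}\equiv(-1)^{j-1}p/j \bmod p^2$, and hence $\phi^*t_\alpha\equiv pL(t_\alpha)$. So $\phi^*$ kills the constant term of $f$ and all monomials of degree at least two, and
\[
\phi^*f-f^p\equiv p\sum_\alpha\sigma(c_\alpha)L(t_\alpha).
\]
As $W[[t]]/(t)^p$ is free over $W$, we may divide by $p$.
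\end{proof}

\begin{proposition}\label{prop:width}
Let $Z\subset\Sigma(S)$ be a subvariety and let $y\in Z$ be a smooth point. Let $B$ be a ring of endomorphisms of $A_y$ which deform over the completion of $Z$ at $y$, and let $U_B\subset T_y\Ac_k$ be the space of first-order deformations to which $B$ extends. For $r<p$, every $r$-jet in $Z$ centred at $y$ has width at most
\[
\dim\,(T_yS_k\cap U_B).
\]
In particular, taking $B=\Zb$, it has width at most $n$.
\end{proposition}

\begin{proof}
By (2), the sections $a_i$ and $b_i-\sum_jL(t_{ij})a_j$ are horizontal modulo $(t)^{p-1}$. They therefore give the Taylor trivialisation to every order $r<p$. Let $\Nc$ be the span of the $a_i(y)$. Then $\Ec$ is the graph of the matrix $(L(t_{ij}))$. For an $r$-jet $\gamma$ in $Z$ we write
\[
\big(\gamma^*L(t_\alpha)\big)_\alpha=\sum_I\tau_Iu^I,
\]
and we regard the $\tau_I$ as vectors in $T_y\Ac_k$ by means of the coordinates $t_\alpha$. Let $\mathrm{Fr}$ be the bijection of $T_y\Ac_k$ which raises each coordinate to the $p$-th power.

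Since $y\in\Sigma(S)$, the local equations of $S_W$ have constant term in $p^2W$. Lemmas \ref{lemma:equations} and \ref{lemma:linear} show that the $\tau_I$ lie in $\mathrm{Fr}(T_yS_k)$.

By (3), the deformation locus of $B$ is given by equations $\prod q_\alpha^{m_\alpha}=1$. Its tangent space $U_B$ is given by the linear forms with coefficients $m_\alpha\bmod p$, so that $\mathrm{Fr}(U_B)=U_B$. The map $1+t\mapsto L(t)$ is a homomorphism modulo the $p$-th power of the maximal ideal. Thus $\sum m_\alpha\gamma^*L(t_\alpha)=0$, that is, $\tau_I\in U_B$. Altogether the $\tau_I$ lie in $\mathrm{Fr}(T_yS_k\cap U_B)$.
\end{proof}

\subsection{The degree of the equations}
We write $F$ for the absolute Frobenius of $\Ac_k$. The Hasse invariant $\Ha\in H^0(\Ac_k,\lambda^{p-1})$ is the determinant of the Hasse--Witt map $h\colon F^*(\Hc/\Ec)\to\Hc/\Ec$.

\begin{lemma}\label{lemma:pole}
Let $u,v\in H^0(\Ac_W,\lambda^w)$, with $v$ non-zero modulo $p$. Then $\Ha\cdot v^{2p}\cdot\delta(u/v)$ extends to a section of $\lambda^{2pw+p-1}$ on $\Ac_k$.
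\end{lemma}

\begin{proof}
The assertion is local on $\Ac$. We may thus trivialise $\lambda$ and choose \'etale coordinates $z_\alpha$ and a $\sigma$-semilinear Frobenius lift $\phi'$, defined at non-ordinary points as well. Let $\delta'$ be the associated operator. On the ordinary locus $\phi^*-\phi'^*\equiv p\,\xi\bmod p^2$ for a section $\xi$ of $F^*T\Ac_k$, and
\[
\delta(u/v)=\frac{v^p\,\delta'u-u^p\,\delta'v}{v^{2p}}+\Big\langle\xi,F^*\frac{v\,du-u\,dv}{v^2}\Big\rangle .
\]
It remains to see that $\Ha\cdot\xi$ is regular.

Let $\Phi\colon\phi^*\Hc\to\Hc$ and $\Phi'\colon\phi'^*\Hc\to\Hc$ be the crystalline Frobenius maps. They are related by the Taylor formula. As $p$ is odd, for a local section $s$ of $\Ec$ it reads
\[
\Phi(\phi^*s)\equiv\Phi'(\phi'^*s)+p\sum_\alpha\xi(z_\alpha)\,\Phi'(\phi'^*\nabla_{\partial/\partial z_\alpha}s)\bmod p^2 .
\]
The left-hand side lies in $\Ec$, because $\Phi$ is induced by an isogeny. The term $\Phi'(\phi'^*s)$ is regular and divisible by $p$. We project to $\Hc/\Ec$ and divide by $p$. This shows that $h\circ\xi$ is regular, where $\xi$ is viewed as a map $F^*\Ec\to F^*(\Hc/\Ec)$ through the Kodaira--Spencer embedding. That embedding is locally split, so $\det(h)\cdot\xi$ is regular.
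\end{proof}

\begin{corollary}\label{cor:count}
There is a constant $C$ such that, for $p$ large, $\Sigma(S)$ has at most $Cp^n$ isolated points.
\end{corollary}

\begin{proof}
The line bundle $\lambda$ extends to an ample one on the minimal compactification $\Ac^*$, and sections of its powers on $\Ac_k$ extend to $\Ac_k^*$ since $g\ge 2$ (see \cite[Chapter V]{FC}). Let $\overline S$ be the closure of $S$ in $\Ac^*$. Over $R$, and for a suitable weight $w$, we choose sections $u_1,\dots,u_a$ of $\lambda^w$ which define $\overline S$, and non-zero sections $v_1,\dots,v_b$ without common zero.

Put $j=2pw+p-1$. By Lemmas \ref{lemma:equations} and \ref{lemma:pole}, the part of $\Sigma(S)$ where $v_i\ne 0$ is open in the common zero set of a family of sections of $\lambda^j$ on $\overline S_k$. Intersecting an irreducible variety with the zero set of one such section does not increase its total degree with respect to $\lambda^j$. The common zero set thus has at most $j^n\deg_\lambda\overline S$ isolated points. Summing over $i$ gives the bound.
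\end{proof}

\section{The expected dimension}\label{sec:dim}

\subsection{Subvarieties of $\Ac$}
We can now prove Theorem \ref{thm:general}. By assumption $\langle S\rangle=\Ac$, and the generic Mumford--Tate group is $\GSp_{2g}$. We apply Proposition \ref{prop:jets} with
\[
T=S,\qquad d=n,\qquad e=\max(n-c,0)+1 .
\]
The required inequality holds, as $d+\dim T-\dim\Ac=n-c$. We obtain $r$ and $E$.

Let $p>r$ be large and let $Z$ be an irreducible component of $\Sigma(S)$ of dimension at least $e$. Every smooth point of $Z$ is the centre of an $r$-jet of dimension $e$ in $Z$. By Proposition \ref{prop:width} this jet has width at most $n$, so its centre lies on $E_k$. Therefore $Z\subset E_k$.

The components of $\Sigma(S)\setminus E_k$ thus have dimension at most $\max(n-c,0)$. Equality follows from Lemma \ref{lemma:equations}, and the bound on the isolated points is Corollary \ref{cor:count}. \qed

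\subsection{The Torelli locus}\label{sub:Torelli}
Let $g\ge4$. For the rest of the article, $S\subset\Ac_{\Qbar}$ is the locus of Jacobians of non-hyperelliptic curves. It is a smooth locally closed subvariety, and the moduli scheme of non-hyperelliptic curves with level structure is finite \'etale over it (see \cite{OSt}). The mapping class group surjects onto $\mathrm{Sp}_{2g}(\Zb)$, so $S$ is irreducible and lies in no proper special subvariety. Here $n=3g-3$ and $c=\binom{g-2}{2}$, whence $n-c=e_g$.

For $p$ large the Torelli map to $S$ remains finite \'etale over $W$. A non-hyperelliptic curve over $k$ is then pre-$W_2$-canonical if and only if its Jacobian, with any level structure, lies in $\Sigma(S)$. Parts (a) and (b) of Theorem \ref{thm:main} are thus special cases of Theorem \ref{thm:general}.

\section{Existence}\label{sec:exist}

It remains to prove part (c). We fix $4\le g\le 9$ and write $m=m_g$. A CM Jacobian supplies a point of $\Sigma(S)$, and Lemma \ref{lemma:equations} supplies a component of dimension at least $e_g$ through it. The difficulty is that this point lies on special subvarieties, which might contain the whole component.

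\subsection{Six CM curves}

\begin{lemma}\label{lemma:curves}
There exist a non-hyperelliptic curve $C/\Qbar$ of genus $g$, a point $P\in C$ and a CM field $K\subset\Qb(\zeta_m)$ of degree $2g$ with the following properties. We view $\Gamma=\Gal(K/\Qb)$ as a quotient of $(\Zb/m)^\times$.
\begin{enumerate}
\item[(a)] The Jacobian of $C$ has complex multiplication by $K$. Its CM type is represented by the set of integers $\Psi$ in the table below.
\item[(b)] For $j\in\Psi$, the eigenform $\omega_j\in H^0(C,\Omega^1_C)$ vanishes to order exactly $j-1$ at $P$.
\item[(c)] The Mumford--Tate group of the Jacobian is a maximal torus of $\GSp_{2g}$.
\end{enumerate}
\[
\begin{array}{c|c|l}
g&m&\Psi\\ \hline
4&15&1,2,4,7\\
5&11&1,2,3,6,7\\
6&13&1,2,3,4,7,8\\
7&43&1,2,3,4,5,9,10\\
8&17&1,2,3,4,5,9,10,11\\
9&19&1,2,3,4,5,6,10,11,12
\end{array}
\]
\end{lemma}

\begin{proof}
Property (b) says that $\Psi$ is the gap sequence at $P$. It differs from $\{1,\dots,g\}$ and from $\{1,3,\dots,2g-1\}$, so (b) implies that $C$ is not hyperelliptic. By \cite[Lemma 2]{Kub}, property (c) is equivalent to $\sum_{j\in\Psi}\chi(j)\ne0$ for all odd characters $\chi$ of $\Gamma$.

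For $g=4$ we take $y^3=x^5+1$ with its point at infinity, and $K=\Qb(\zeta_{15})$. The forms are $x^{a-1}y^{-b}dx$ with $j=5b-3a\in\{1,2,4,7\}$. The four character sums are $2$, $2$ and $\pm2\sqrt{-1}$.

In the other cases $m$ is prime. We write $[j]$ for the least non-negative residue of $j$ modulo $m$. The curve $C_b\colon y^m=x(1-x)^b$, for $1\le b\le m-2$, has genus $(m-1)/2$ and an action of $\mu_m$. For $0<j<m$ the eigenform
\[
\omega_j=y^j(1-x)^{-\lfloor bj/m\rfloor}\frac{dx}{x(1-x)}
\]
has orders $j-1$, $[bj]-1$ and $m-j-[bj]-1$ at the points over $0$, $1$ and $\infty$. So the CM type of $C_b$ is $\Psi_b=\{j: j+[bj]<m\}$. Its indicator function is $2-(j+[bj]+[-(b+1)j])/m$. For $\chi$ odd this gives
\begin{equation}\label{eqn:Bernoulli}
\sum_{j\in\Psi_b}\chi(j)=-B_{1,\chi}\big(1+\bar\chi(b)+\bar\chi(-b-1)\big),
\end{equation}
and the generalised Bernoulli number $B_{1,\chi}$ is non-zero.

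For $g=5,6,8,9$ we take $C=C_2$, the point $P$ over $0$, and $K=\Qb(\zeta_m)$. The last factor in \eqref{eqn:Bernoulli} can vanish only if $\chi(2)$ has order $3$. For $m=11,17$ this is impossible, as $3\nmid m-1$. For $m=13,19$ the number $2$ is a primitive root, so $\chi(2)$ has even order.

For $g=7$ we start from $C_6$ with $m=43$. The local exponents $1,6,36$ form a subgroup of $(\Zb/43)^\times$. Hence $C_6$ has an automorphism of order $3$ which permutes the three ramification points cyclically and permutes the lines spanned by $\omega_j,\omega_{[6j]},\omega_{[36j]}$. Let $C$ be the quotient, $P$ the image of the ramification points, and $K$ the fixed field of this subgroup. The set $\Psi_6$ consists of the orbits
\begin{gather*}
\{1,6,36\},\ \{2,12,29\},\ \{3,18,22\},\ \{4,24,15\},\\
\{5,30,8\},\ \{9,11,23\},\ \{10,17,16\}.
\end{gather*}
Each orbit contributes one $K$-eigenform on $C$, whose order at $P$ is the least element of the orbit minus one. For a character of $\Gamma$, the last factor in \eqref{eqn:Bernoulli} equals $3$.
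\end{proof}

We denote by $x\in S(\Qbar)$ the Jacobian of $C$, with some level structure.

\subsection{The special subvarieties through $x$}
Let $H\subset\Gamma$ be a subgroup. We call $i,j\in\Psi$ \emph{$H$-related} if $-j/i\in H$. Let $D_H$ be the number of unordered $H$-related pairs, where $i=j$ is allowed. Let $s_H$ be the number of distinct integers $i+j$ with $i,j\in\Psi$ not $H$-related, and put
\[
t_H=3g-3-s_H .
\]

\begin{lemma}\label{lemma:special}
Let $X\subsetneq\Ac$ be a special subvariety of positive dimension through $x$, with generic Mumford--Tate group $G$. Then $G^{\rm ad}$ is $\Qb$-simple, and there is a proper subgroup $H\subset\Gamma$ with the following properties.
\begin{enumerate}
\item[(a)] The generic endomorphism algebra on $X$ is $K^H$, and $\dim X=D_H$.
\item[(b)] The first-order deformations of $x$ in $S$ to which the action of $K^H$ extends form a space of dimension at most $t_H$.
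\end{enumerate}
\end{lemma}

\begin{proof}
The group $G$ contains the maximal torus of Lemma \ref{lemma:curves}(c). The weights $\epsilon_j$ of this torus on $H^1(C)$ are indexed by $j\in\Gamma$. The roots of $\GSp_{2g}$ are the $\epsilon_j-\epsilon_i=\epsilon_{-i}-\epsilon_{-j}$ with $i\ne j$.

Write $i\sim j$ if $i=j$ or $\epsilon_j-\epsilon_i$ is a root of $G$. The roots of $G$ form a closed symmetric subsystem, so this is an equivalence relation. It is invariant under $\Gamma$ because $G$ is defined over $\Qb$. Its classes are therefore the cosets of a subgroup $H$, which is proper as $G\ne\GSp_{2g}$.

The simple factors of $G^{\rm ad}_{\Qbar}$ correspond to the cosets of $\pm H$, and the Galois group permutes them transitively. The commutant of $G$ is $K^H$. The dimension of $X$ is the number of roots $\epsilon_j-\epsilon_{-i}$ of $G$ with $i,j\in\Psi$, which is $D_H$.

A tangent vector to $S$ at $x$ is a linear form on $H^0(C,(\Omega^1_C)^{\otimes2})$. Its Kodaira--Spencer map is $K^H$-linear if and only if it kills $\omega_i\omega_j$ whenever $i$ and $j$ are not $H$-related. These products have $s_H$ different orders of vanishing at $P$, so they span a space of dimension at least $s_H$.
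\end{proof}

\begin{lemma}\label{lemma:table}
Let $H\subset\Gamma$ be a proper subgroup with $D_H\ge e_g$. Then $\Gamma$ is cyclic and $2t_H-D_H<e_g$.
\end{lemma}

\begin{proof}
Put $h=|H|$. If $-1\in H$, then $D_H=[\Gamma:H]\binom{h/2+1}{2}$. Otherwise $D_H\le\frac12[\Gamma:H]\lfloor h^2/4\rfloor$. This gives $D_H\le 6<e_g$ for $g=4,5$. For $g\ge6$ the group $\Gamma$ is cyclic, and the same formulae leave only the cases below. For $h$ even, two elements are $H$-related if they lie in the same class. For $h$ odd, they are $H$-related if they lie in two classes joined by a bar.
\[
\begin{array}{c|c|l|c|c|c}
g&h&\text{classes of $\Psi$ modulo $H$}&D_H&s_H&t_H\\ \hline
6&6&\{1,3,4\},\ \{2,7,8\}&12&8&7\\
6&4&\{1,8\},\ \{2,3\},\ \{4,7\}&9&11&4\\
7&7&\{1,4,9,10\}|\{2,3,5\}&12&13&5\\
8&8&\{1,2,4,9\},\ \{3,5,10,11\}&20&12&9\\
8&4&\{1,4\},\ \{2,9\},\ \{3,5\},\ \{10,11\}&12&15&6\\
8&2&\text{singletons}&8&17&4\\
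9&9&\{1,4,5,6,11\}|\{2,3,10,12\}&20&18&6\\
9&6&\{1,11,12\},\ \{2,3,5\},\ \{4,6,10\}&18&17&7\\
9&3&\{1,11\}|\{12\},\ \{2,3\}|\{5\},\ \{4,6\}|\{10\}&6&21&3\\
9&2&\text{singletons}&9&19&5
\end{array}
\]
In every row $2t_H-D_H\le 2<e_g$.
\end{proof}

\subsection{Conclusion}
Let $p\equiv1\bmod m$ be large. Then $p$ splits completely in $K$, and the $p$-divisible group of the abelian scheme $x_W$ is a product of groups of height one. So $x_k$ is ordinary and $x_W$ is its canonical lift. In particular $x_k\in\Sigma(S)$. We choose an irreducible component $Z_p$ of $\Sigma(S)$ through $x_k$. By Lemma \ref{lemma:equations} it has dimension at least $e_g$. Part (c) of Theorem \ref{thm:main} is now a consequence of the following assertion.

\begin{proposition}
Let $E$ be any finite union of proper special subvarieties of $\Ac$. Then $Z_p\not\subset E_k$ for all large $p\equiv 1\bmod m$.
\end{proposition}

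\begin{proof}
Suppose not. Then there is a closed irreducible subvariety $T$ of $S\cap E$ with $Z_p\subset T_k$ for infinitely many $p$. We choose $T$ of minimal dimension and only consider these primes from now on. We have $x\in T$ and $\dim T\ge e_g$.

Let $H$ be the subgroup attached to $\langle T\rangle$ by Lemma \ref{lemma:special}. Then $D_H\ge e_g$, so Lemma \ref{lemma:table} applies. There is a finite surjection $T'\to T$, with $T'$ normal and irreducible, over which an order $B\subset K^H$ acts on the universal abelian scheme. We spread out these data.

For a point $y'$ of $T'$ or of its model, with image $y$, let $t(y')$ be the dimension of the space of vectors in $T_yS$ whose Kodaira--Spencer map is $B$-linear. This is the space $T_yS\cap U_B$ of Proposition \ref{prop:width}. It is the kernel of a map of vector bundles, so $t$ is upper semicontinuous.

At each point of $T'$ above $x$, the field $K^H$ embeds into $K$. The image is $K^H$ itself since $\Gamma$ is cyclic, and Lemma \ref{lemma:special}(b) gives $t\le t_H$ there. For $p$ large, the same bound holds at the points of $T'_k$ above $x_k$. At a general point of $T'$, all tangent vectors of $T$ preserve the action of $B$. Hence
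\begin{equation}\label{eqn:dimT}
\dim T\le t_H .
\end{equation}

\begin{claim}
Let $p$ be large, $r<p$, and let $y$ be a general point of $Z_p$. Then every $r$-jet in $Z_p$ centred at $y$ has width at most $t_H$.
\end{claim}

Indeed, choose an irreducible subvariety $Z'\subset T'_k$ which is finite and surjective over $Z_p$. It contains a point above $x_k$, so $t(y')\le t_H$ for a general $y'\in Z'$. The image $y$ of $y'$ is a smooth point of $Z_p$, and the completed local ring of $Z_p$ at $y$ injects into that of $Z'$ at $y'$. The equations of Subsection \ref{sub:ST}(3) for $B$ hold in the latter ring, and hence in the former. Thus $B$ deforms over the completion of $Z_p$ at $y$, and the claim follows from Proposition \ref{prop:width}.

By \eqref{eqn:dimT} and Lemma \ref{lemma:table},
\[
t_H+\dim T-\dim\langle T\rangle\le 2t_H-D_H<e_g .
\]
We may therefore apply Proposition \ref{prop:jets} to $T$, with $d=t_H$ and $e=e_g$. It yields a finite union $E'$ of special subvarieties strictly contained in $\langle T\rangle$, and the claim shows that $Z_p\subset E'_k$ for $p$ large. So some irreducible component of $T\cap E'$ contains $Z_p$ in its reduction for infinitely many $p$. But $T\not\subset E'$ by the definition of $\langle T\rangle$, and this contradicts the minimality of $T$.
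\end{proof}

\begin{thebibliography}{Moo98b}

\bibitem[A'C79]{AC} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. \textbf{54} (1979), 318--327.

\bibitem[Bui96]{Bui} A. Buium, \emph{Geometry of $p$-jets}, Duke Math. J. \textbf{82} (1996), 349--367.

\bibitem[Col87]{Col} R. Coleman, \emph{Torsion points on curves}, in: Galois representations and arithmetic algebraic geometry, Adv. Stud. Pure Math. \textbf{12} (1987), 235--247.

\bibitem[DO86]{DO} B. Dwork, A. Ogus, \emph{Canonical liftings of Jacobians}, Compositio Math. \textbf{58} (1986), 111--131.

\bibitem[FC90]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Ergeb. Math. Grenzgeb. (3) \textbf{22}, Springer, 1990.

\bibitem[Kat81]{Katz} N. Katz, \emph{Serre--Tate local moduli}, in: Surfaces alg\'ebriques, Lecture Notes in Math. \textbf{868} (1981), 138--202.

\bibitem[Kub65]{Kub} T. Kubota, \emph{On the field extension by complex multiplication}, Trans. Amer. Math. Soc. \textbf{118} (1965), 113--122.

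\bibitem[MPT19]{MPT} N. Mok, J. Pila, J. Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. \textbf{189} (2019), 945--978.

\bibitem[Moo98a]{MooI} B. Moonen, \emph{Linearity properties of Shimura varieties, I}, J. Algebraic Geom. \textbf{7} (1998), 539--567.

\bibitem[Moo98b]{MooII} B. Moonen, \emph{Linearity properties of Shimura varieties, II}, Compositio Math. \textbf{114} (1998), 3--35.

\bibitem[Moo10]{Moo10} B. Moonen, \emph{Special subvarieties arising from families of cyclic covers of the projective line}, Doc. Math. \textbf{15} (2010), 793--819.

\bibitem[OSe86]{OS} F. Oort, T. Sekiguchi, \emph{The canonical lifting of an ordinary Jacobian variety need not be a Jacobian variety}, J. Math. Soc. Japan \textbf{38} (1986), 427--437.

\bibitem[OSt80]{OSt} F. Oort, J. Steenbrink, \emph{The local Torelli problem for algebraic curves}, in: Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980, 157--204.

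\bibitem[Ray83]{Ray} M. Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. \textbf{71} (1983), 207--233.

\bibitem[Tsi18]{Tsi} J. Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal{A}_g$}, Ann. of Math. \textbf{187} (2018), 379--390.

\bibitem[Urb22]{Urb} D. Urbanik, \emph{Algebraic cycle loci at the integral level}, preprint, 2022.

\end{thebibliography}

\end{document}
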